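\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mF}{\mathcal F}
\newcommand{\mY}{\mathcal Y}
\newcommand{\mA}{\mathcal A}
\newcommand{\mG}{\mathcal G}
\newcommand{\mC}{\mathcal C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\sz}{\sideset{}{'}\sum_z}

\title[Uniqueness and global attraction of ground states]{Uniqueness and Global Attraction of Ground States in the Diffusion-Dominated Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
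We study Keller--Segel type equations with porous medium diffusion and attractive Riesz kernel $|x|^k/k$, $-N<k<0$, in the diffusion-dominated regime. We complete the classification of stationary states: modulo translations, there is exactly one if the diffusion exponent is below an explicit threshold, and none otherwise. For $k\ge-1$ we prove that no mass escapes to infinity, and that every bounded free energy solution with finite second moment converges to the global minimiser of the free energy. This holds in any dimension, for all diffusion-dominated exponents, and with no symmetry or smallness assumption. It includes the three-dimensional Newtonian model for every $m>4/3$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the equilibria and the long-time behaviour of
\begin{equation}\label{eq:KS}
\partial_t\rho=\Delta\rho^m+\chi\nabla\cdot(\rho\nabla S_k),\qquad S_k:=W_k\ast\rho,\qquad W_k(x):=\frac{|x|^k}{k},
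\end{equation}
on $\RR_+\times\RR^N$, where $\chi>0$ and $k\in(-N,0)$. Mass and centre of mass are conserved, and we normalise them by working in
\[
\mY:=\Big\{\rho\in L^1_+(\RR^N)\cap L^m(\RR^N):\ \|\rho\|_1=1,\ \int x\rho\,dx=0\Big\}.
\]
The equation dissipates the free energy
\[
\mF[\rho]:=\frac1{m-1}\int\rho^m\,dx+\frac\chi2\iint W_k(x-x')\rho(x)\rho(x')\,dxdx'.
\]
Throughout the paper we are in the \emph{diffusion-dominated regime}
\[
m>m_c:=1-\frac kN,\qquad\text{that is,}\qquad \kappa:=N(m-1)+k>0 .
\]
We also need the exponent
\[
m^*:=\frac{2-k-N}{1-k-N}\quad\text{if }k<1-N,\qquad m^*:=+\infty\quad\text{if }k\ge1-N.
\]

Carrillo, Hoffmann, Mainini and Volzone \cite{CHMV} proved that stationary states are radially decreasing, that global minimisers of $\mF$ exist and are stationary states if $m<m^*$, and that stationary states are unique if $N=1$. They left two problems open: uniqueness in general, and the long-time asymptotics. Our main results answer the first completely, and the second for $k\ge-1$.

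\begin{theorem}\label{thm:main1}
Let $N\ge1$, $\chi>0$, $k\in(-N,0)$ and $m>m_c$. If $m<m^*$, then \eqref{eq:KS} has exactly one stationary state in $\mY$ in the sense of Definition \ref{def:ss}, and it is the unique global minimiser of $\mF$ in $\mY$. If $m\ge m^*$, there is no stationary state in that sense.
\end{theorem}

\begin{theorem}\label{thm:main2}
Let $N\ge1$, $\chi>0$, $k\in(-N,0)$ with $k\ge-1$, and $m>m_c$. Let $\rho_0\in\mY\cap L^\infty(\RR^N)$ have finite second moment, and let $\rho$ be a free energy solution of \eqref{eq:KS} with datum $\rho_0$ (Definition \ref{def:sol}). Then
\begin{equation}\label{eq:tight}
\sup_{t\ge0}\int_{|x|>R}|x|\,\rho(t,x)\,dx\le\frac CR\qquad\text{for all }R>0,
\end{equation}
where $C$ depends only on $N,k,m,\chi$ and $\int|x|^2\rho_0\,dx$. Moreover, as $t\to\infty$,
\[
\rho(t)\to\bar\rho\quad\text{in }L^p(\RR^N)\text{ for all }1\le p<\infty,\qquad \mF[\rho(t)]\to\mF[\bar\rho],
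\]
where $\bar\rho$ is the unique global minimiser of $\mF$ in $\mY$.
\end{theorem}

For $N\ge3$ such solutions exist for all the data and parameters in Theorem \ref{thm:main2}, see Remark \ref{rem:exist}. For $N\le2$ the theorem applies to any solution in this class, and we do not discuss existence. The choice $N=3$, $k=-1$, $m>4/3$ is the classical degenerate Keller--Segel, or Smoluchowski--Poisson, system. It models chemotaxis with volume effects as well as overdamped self-gravitating gases, and $\bar\rho$ is then the Lane--Emden profile.

Uniqueness has received much attention since \cite{CHMV}. The radial Newtonian case goes back to Lieb and Yau \cite{LY}, see also Kim and Yao \cite{KY}. Kernels with $k\le2-N$ were treated by Calvez, Carrillo and Hoffmann \cite{CCH}, and the fractional case also by Chan, Gonz\'alez, Huang, Mainini and Volzone \cite{CGHMV}. Delgadino, Yan and Yao \cite{DYY} proved uniqueness for general attractive kernels when $m\ge2$, and showed that it fails for some kernels when $m<2$. What Theorem \ref{thm:main1} adds is the remaining range $2-N<k<0$, $m_c<m<2$, and the sharpness of $m^*$. Both proofs are short.

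The main contribution is Theorem \ref{thm:main2}. Since $W_k$ vanishes at infinity, the free energy does not prevent a solution from splitting or from losing mass at infinity. This is the obstacle singled out in the survey \cite{CCY}. Convergence for general data was proved by Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} for the logarithmic kernel in the plane, which grows at infinity. The recent preprint \cite{NL} still lists this as the only known case. For the Newtonian kernel in dimension $N\ge3$, convergence of radial solutions is due to \cite{KY}. Shu obtained tightness for classes of bounded kernels, for even data of subcritical energy on the line with $m>2$ \cite{Shu1}, and for radial solutions in the plane \cite{Shu2}. Deng proved a spectral gap at the minimiser for $m\ge2$ \cite{Deng1} and used it to study special compactly supported solutions \cite{Deng2}. To our knowledge, convergence for general data was not known for any $k<0$. The range $k<-1$, which contains the Newtonian kernel for $N\ge4$, is not covered here and remains open.

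Let us explain the proof of \eqref{eq:tight}. For a unit vector $\theta$, the time derivative of $U(a)=\int(x\cdot\theta-a)_+\rho\,dx$ is the pressure $\int\rho^m$ on the hyperplane $\{x\cdot\theta=a\}$ minus the attraction across it. Where $U$ is touched from above by a flat parabola, all slabs around the hyperplane carry little mass. Adding a local entropy to $U$ converts this into a bound on the pressure, and for $k>-1$ the attraction wins. For $k=-1$ the two terms have the same order. We then gain a large constant by cutting the hyperplane into pieces which move independently and so avoid clusters of mass.

Several ingredients are borrowed. The sign of the attraction on convex test functions is exploited in \cite{Shu1}. In one dimension, $U$ is the unknown of the dual porous medium equation \cite{Vaz}. Sliding parabolas and measuring their contact set is the Alexandrov--Bakelman--Pucci method \cite{CC}.

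Plan of the paper: Section \ref{sec:ss} classifies the stationary states. Section \ref{sec:conf} proves the confinement estimate \eqref{eq:tight}, and Section \ref{sec:conv} deduces convergence. The local entropy estimate is proved in Appendix \ref{app}.

\section{Stationary States}\label{sec:ss}

If $\rho$ solves \eqref{eq:KS} and has unit mass, then for $h,r>0$
\begin{equation}\label{eq:scale}
h^{-1}\rho(r^2h^{1-m}t,rx)\quad\text{solves \eqref{eq:KS} with }\ \tilde\chi=\chi h^{2-m}r^{N+k}\ \text{ and has mass }\ \frac1{hr^N}.
\end{equation}
Taking $h=r^{-N}$ and $r^\kappa=\chi$, we may assume $\chi=1$ in both theorems. We do so unless stated otherwise. The following notion is that of \cite{CHMV}.

\begin{definition}\label{def:ss}
A density $\rho\in L^1_+\cap L^\infty(\RR^N)$ of unit mass is a \textbf{stationary state} if $\rho^m\in W^{1,2}_{loc}$, $\nabla S_k\in L^1_{loc}$ and $\nabla\rho^m=-\chi\rho\nabla S_k$ in distributions. When $k\le1-N$, it must in addition belong to $C^{0,\alpha}(\RR^N)$ for some $\alpha\in(1-k-N,1)$.
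\end{definition}

We use the following known facts. Items (i)--(iii) are from \cite{CHMV}, and (iv) follows from (i) and the sharp functional inequality of \cite{CCH}.

\begin{proposition}\label{prop:known}
Let $k\in(-N,0)$ and $m>m_c$.
\begin{enumerate}[(i)]
\item Up to a translation, a stationary state is radially non-increasing, continuous and compactly supported, and $\frac m{m-1}\rho^{m-1}+\chi S_k$ is constant on its support.
\item Global minimisers of $\mF$ in $\mY$ exist and are compactly supported. If $m<m^*$, they are stationary states.
\item If $N=1$, there is at most one stationary state in $\mY$.
\item If $N\ge2$ and $k\le2-N$, there is at most one stationary state in $\mY$.
\end{enumerate}
\end{proposition}

\subsection{Uniqueness of Stationary States}
For $k>2-N$ the attractive force is monotone with respect to mass concentration. This property underlies the comparison principle of \cite{KY}, and we combine it with a sliding argument.

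\begin{proposition}\label{prop:uniq}
If $2-N<k<0$ and $m>m_c$, there is at most one stationary state in $\mY$.
\end{proposition}

\begin{proof}
For a bounded radial density put $M_\rho(r):=\int_{B_r}\rho$ and $p_\rho:=\frac m{m-1}\rho^{m-1}$. The function $\Delta W_k=(N+k-2)|x|^{k-2}$ is positive, locally integrable and radially decreasing, and
\[
|\partial B_r|\,(W_k\ast\rho)'(r)=\int(\Delta W_k\ast\one_{B_r})\,\rho\,dx .
\]
Since $\Delta W_k\ast\one_{B_r}$ is positive and radially non-increasing, the layer cake formula gives
\begin{equation}\label{eq:mono}
M_\rho\ge M_{\tilde\rho}\quad\Longrightarrow\quad(W_k\ast\rho)'\ge(W_k\ast\tilde\rho)'>0\quad\text{on }(0,\infty).
\end{equation}

Let $\rho,\tilde\rho\in\mY$ be stationary states and $\rho_\lambda(x):=\lambda^N\rho(\lambda x)$. Denote by $R_\lambda$ and $\tilde R$ the radii of the supports of $\rho_\lambda$ and $\tilde\rho$. By Proposition \ref{prop:known}(i), $M_{\rho_\lambda}\ge M_{\tilde\rho}$ holds for large $\lambda$ and fails for small $\lambda$. Let $\lambda$ be the least value for which it holds, and suppose that $\lambda>1$. Then $R_\lambda\le\tilde R$, and by scaling and \eqref{eq:mono},
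\[
-p_{\rho_\lambda}'=\lambda^\kappa(W_k\ast\rho_\lambda)'>(W_k\ast\tilde\rho)'=-p_{\tilde\rho}'\qquad\text{on }(0,R_\lambda).
\]
Thus $p_{\rho_\lambda}-p_{\tilde\rho}$ is strictly decreasing on $[0,R_\lambda]$. It is positive at $0$, since otherwise $M_{\rho_\lambda}<M_{\tilde\rho}$ near $0$. Also $R_\lambda<\tilde R$, since otherwise $\rho_\lambda>\tilde\rho$ on $[0,\tilde R)$, whereas the masses are equal. Hence $\rho_\lambda-\tilde\rho$ changes sign exactly once, and $M_{\rho_\lambda}>M_{\tilde\rho}$ on $(0,\tilde R)$.

Fix $R'\in(R_\lambda,\tilde R)$ and a small $\eps>0$. For $\lambda'<\lambda$ close to $\lambda$ we have $\rho_{\lambda'}>\tilde\rho$ on $[0,\eps]$, $M_{\rho_{\lambda'}}>M_{\tilde\rho}$ on $[\eps,R']$, and $M_{\rho_{\lambda'}}=1$ beyond $R'$. This contradicts the minimality of $\lambda$. So $\lambda\le1$ and $M_\rho\ge M_{\tilde\rho}$. Exchanging $\rho$ and $\tilde\rho$ gives equality.
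\end{proof}

\subsection{Sharpness of the Exponent $m^*$}

\begin{proposition}\label{prop:sharp}
If $k<1-N$ and $m\ge m^*$, there is no stationary state.
\end{proposition}

\begin{proof}
Let $\rho$ be one, radially non-increasing with support $\overline{B_R}$. Its H\"older exponent satisfies $\alpha>1-k-N\ge1/(m-1)$. Hence
\[
S_k(R)-S_k(r)=\tfrac m{m-1}\rho(r)^{m-1}=o(R-r)\qquad\text{as }r\uparrow R.
\]
Let $R/2<r<R$, and let $x^*$ be the reflection of $x$ in $\{x_1=(R+r)/2\}$. Then
\[
S_k(R)-S_k(r)=\int_{x_1<(R+r)/2}\big[W_k(Re_1-x)-W_k(re_1-x)\big]\big[\rho(x)-\rho(x^*)\big]dx,
\]
and both brackets are non-negative. On $B_{R/4}$ we have $\rho(x^*)=0$, and the first bracket is at least $c(R-r)$ with $c>0$ independent of $r$. This is a contradiction.
\end{proof}

Theorem \ref{thm:main1} follows from Propositions \ref{prop:known}, \ref{prop:uniq} and \ref{prop:sharp}. The obstruction for $m\ge m^*$ is the H\"older condition in Definition \ref{def:ss}. For every $m>m_c$, differentiating $\mF$ along the flow of $\xi$ shows that minimisers satisfy the weaker identity \eqref{eq:weak} below with $v=0$.

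\section{Confinement of Mass}\label{sec:conf}

From now on $k\ge-1$. Constants $c,C>0$ depend only on $N,k,m$, and further dependence is shown by subscripts. We write $\rho(E):=\int_E\rho\,dx$, and $d\theta$ is the uniform probability measure on $\Sp$. For a Lipschitz vector field $\xi$ let
\[
A[\xi]:=\frac12\iint\big(\xi(x)-\xi(x')\big)\cdot(x-x')\,|x-x'|^{k-2}\rho(x)\rho(x')\,dxdx'.
\]
The integrand is non-negative when $\xi$ is the gradient of a convex function.

\begin{definition}\label{def:sol}
A \textbf{free energy solution} is a non-negative $\rho\in C([0,\infty);L^1(\RR^N))\cap L^\infty(\RR_+\times\RR^N)$ for which there is a vector field $v$ such that $\partial_t\rho+\nabla\cdot(\rho v)=0$ in distributions,
\begin{equation}\label{eq:weak}
\int\rho v\cdot\xi\,dx=\int\rho^m\,\nabla\cdot\xi\,dx-\chi A[\xi]\qquad\text{for a.e. $t$ and all }\xi\in C^1_c(\RR^N;\RR^N),
\end{equation}
and
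\begin{equation}\label{eq:EI}
\mF[\rho(t)]+\int_s^t\!\!\int\rho|v|^2\le\mF[\rho(s)]\qquad\text{for }0\le s\le t.
\end{equation}
\end{definition}

By truncation, \eqref{eq:weak} extends to bounded $C^1$ fields with bounded gradient. So mass and centre of mass are conserved. By \eqref{eq:EI} and \cite[Theorem 8.3.1]{AGS}, the solutions in Theorem \ref{thm:main2} are continuous in the quadratic Wasserstein distance. In particular $\int_{|x|>R}|x|^2\rho(t)\to0$ as $R\to\infty$, uniformly on bounded time intervals.

If $N\ge2$, then $k\ge1-N$, and $\nabla S_k$ is bounded in $L^p$ for all large $p<\infty$. This is the Hardy--Littlewood--Sobolev (HLS) inequality, or the Calder\'on--Zygmund inequality when $k=1-N$. Thus \eqref{eq:weak} means
\begin{equation}\label{eq:flux}
\rho v=-\nabla\rho^m-\chi\rho\nabla S_k ,
\end{equation}
with all terms in $L^2_{loc}([0,\infty);L^2)$. The standard chain rule \cite[Lemma 1.5]{AL} then gives
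\begin{equation}\label{eq:chain}
\frac d{dt}\int\omega\,\Psi(\rho)=\int\rho v\cdot\nabla\big(\omega\,\Psi'(\rho)\big)
\end{equation}
for $0\le\omega\in W^{1,\infty}$ and convex $\Psi$ vanishing near $0$ with $\Psi'$ locally Lipschitz.

If $N=1$, then \eqref{eq:weak} means
\begin{equation}\label{eq:1D}
\rho(a)^m-P(a)=\int_a^\infty\rho v\,dx,\qquad P(a):=\chi\iint_{x'<a<x}(x-x')^{k-1}\rho(x)\rho(x')\,dxdx'.
\end{equation}
Here $P$ is bounded, continuous and integrable, so $\rho(t)$ is continuous for a.e. $t$.

\begin{remark}\label{rem:exist}\rm
Let $N\ge3$, $k>1-N$ and $m>m_c$. For every $\rho_0\in L^1_+\cap L^\infty$, Zhang \cite[Theorem 1.1]{Zhang} constructs a mass-preserving weak solution $\rho\in C([0,\infty);L^1)\cap L^\infty(\RR_+\times\RR^N)$ with $\nabla\rho^m\in L^2_{loc}([0,\infty);L^2)$; see also \cite{BRB}. Any such solution is a free energy solution. Indeed, define $v$ by \eqref{eq:flux} and use \eqref{eq:chain} with $\omega=1$ and $\Psi'(\rho)=(\frac m{m-1}\rho^{m-1}-\eps)_+$. As $\nabla S_k$ is bounded, letting $\eps\to0$ shows that $\int\rho|v|^2$ is locally integrable in time and that $\frac d{dt}\int\frac{\rho^m}{m-1}=\int v\cdot\nabla\rho^m$. Mollifying $W_k$ shows that the interaction energy has derivative $\chi\int\rho v\cdot\nabla S_k$. Adding the two gives \eqref{eq:EI} with equality.
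\end{remark}

We measure the spreading of a solution, and the attraction which opposes it, by
\[
U(t,\theta,a):=\int(x\cdot\theta-a)_+\,\rho(t,x)\,dx,\qquad\Theta(t,a):=\max_{\theta\in\Sp}U(t,\theta,a),
\]
\[
\mA(t,\theta,a):=\iint_{x\cdot\theta\ge a,\ x'\cdot\theta\le a/2}\theta\cdot(x-x')\,|x-x'|^{k-2}\rho(t,x)\rho(t,x')\,dxdx'\qquad(a>0).
\]
The variables $t,\theta$ are often omitted. If $|x|>R$, one of the $2N$ numbers $\pm x_i$ is at least $|x|/\sqrt N$. Therefore
\begin{equation}\label{eq:tau}
\tau(R):=\int_{|x|>R}|x|\rho\,dx\le4N^{3/2}\,\Theta\Big(\frac R{2\sqrt N}\Big).
\end{equation}

\begin{lemma}\label{lem:attr}
Let $\rho\in\mY$, $0<a\le R$ and $\tau(R)\le a/8$. Then $\mA(\theta,a)\ge c\,a^2R^{k-4}\big(U(\theta,a)-\tau(R)\big)$.
\end{lemma}

\begin{proof}
The set $\{x\cdot\theta\ge a\}\cap B_R$ has mass at least $(U-\tau)/R$. Next,
\[
\frac a2=\int\Big(\frac a2-x\cdot\theta\Big)\rho\,dx\le2R\,\rho\big(\{x\cdot\theta\le a/2\}\cap B_R\big)+2\tau,
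\]
so $\{x\cdot\theta\le a/2\}\cap B_R$ has mass at least $a/(8R)$. On the product of these two sets, the kernel in $\mA$ is at least $\frac a2(2R)^{k-2}$.
\end{proof}

\subsection{The Pressure on a Hyperplane}
In this subsection $N\ge2$, $0<\chi\le1$, and $\rho$ is a free energy solution with finite second moment and arbitrary mass $M$. Fix $0<\alpha<\min\{m-m_c,1/N\}$ and define
\[
\Phi(u):=\frac12\int_0^u(1-s^{-\alpha})_+\,ds,\qquad
\mm(x):=1+\int\Big(e^{-|x-x'|}+\chi(1+|x-x'|)^{k-1}\Big)\rho(x')\,dx'.
\]
Note that $0\le\Phi(u)\le u/2$. The next lemma says that, up to a time derivative, the pressure is controlled by the local mass. It is proved in Appendix \ref{app}.

\begin{lemma}[Local entropy estimate]\label{lem:ent}
There is $\beta=\beta(N,k,m)\ge1$ such that for a.e. $t$ and every bounded positive $\omega\in C^1(\RR^N)$ with $|\nabla\omega|\le2\omega$,
\[
\frac d{dt}\int\omega\,\Phi(\rho)+2\int\omega\rho^m+\iint_{|x-x'|\le1}\omega(x)|x-x'|^k\rho(x)\rho(x')\le C\int\omega\,\mm^\beta\rho .
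\]
\end{lemma}

\begin{remark}[Differentiating maxima]\label{rem:env}\rm
Consider a family of functions $f(t)=\int(\psi\rho+\omega\Phi(\rho))\,dx+\text{const}$, with $\nabla\psi$, $\omega\ge0$ and $\nabla\omega$ bounded uniformly over the family. By \eqref{eq:chain}, $f'$ is obtained by integrating these weights against $\rho v$, $\rho v\cdot\nabla\Phi'(\rho)$ and $\Phi'(\rho)\rho v$, which lie in $L^1_{loc}([0,\infty);L^1)$. So $\sup f$ is locally absolutely continuous, and at the Lebesgue points of these three $L^1$-valued maps all members of the family are differentiable. Hence, for a.e. $t$, the derivative of $\sup f$ equals that of any member attaining the supremum at time $t$. With $\omega=0$ this also applies when $N=1$.
\end{remark}

Let $\phi(s):=\log(1+e^s)$ and $w:=\phi''$. Then
\[
0\le\phi(s)-s_+\le e^{-|s|},\qquad\tfrac14e^{-|s|}\le w(s)\le e^{-|s|},\qquad|w'|\le w,\qquad|w''|\le w.
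\]
We replace $U$ by
\begin{equation}\label{eq:V}
V(t,\theta,a):=\int\big[\phi(x\cdot\theta-a)\,\rho+w(x\cdot\theta-a)\,\Phi(\rho)\big]dx .
\end{equation}
With primes denoting derivatives in $a$, we have
\begin{equation}\label{eq:Vprop}
0\le V-U\le2\int e^{-|x\cdot\theta-a|}\rho,\qquad\frac12\int w(x\cdot\theta-a)\rho\le V''\le\frac32\int w(x\cdot\theta-a)\rho .
\end{equation}
Thus $V$ is convex and $-M\le V'\le0$. Moreover, the slab $Z_\sigma(\theta,a):=\{|x\cdot\theta-a|\le\sigma\}$ satisfies
\begin{equation}\label{eq:slab}
\rho\big(Z_\sigma(\theta,a)\big)\le C\int_{a-\sigma}^{a+\sigma}V''\qquad\text{for }\sigma\ge1.
\end{equation}
We shall repeatedly use an elementary fact. If $f\in C^2$ is convex, $g''\le\Lambda$ on $[a-2\sigma,a+2\sigma]$, and $a$ maximises $f-g$ on this interval, then
\begin{equation}\label{eq:touch}
\int_{a-\sigma}^{a+\sigma}f''\le\frac{f(a+2\sigma)+f(a-2\sigma)-2f(a)}\sigma\le4\Lambda\sigma .
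\end{equation}
Finally, put $\psi_0(x):=\phi(x\cdot\theta-a)$. Since $\phi'(0)-\phi'(-2)>1/4$, the pairs of points appearing in $\mA$ already give
\begin{equation}\label{eq:AA}
A[\nabla\psi_0]\ge\tfrac14\mA(\theta,a)\qquad\text{if }a\ge4.
\end{equation}

\begin{lemma}\label{lem:one}
Let $\Lambda\ge1$ and $d\in[2,\infty]$. If $d<\infty$, assume $\chi Md^{k-1}\le1$ and $(1+M)^{1+\beta}\le e^{d/2}$. For a.e. $t$, whenever $a$ maximises $V(t,\theta,\cdot)-\frac\Lambda2(\cdot-y)^2$ on $[a-2d,a+2d]$ for some $y$, we have at $(t,\theta,a)$
\[
V-U\le C\Lambda,\qquad\partial_tV\le C\Lambda^{1+\beta}-\chi A[\nabla\psi_0].
\]
\end{lemma}

\begin{proof}
By \eqref{eq:slab} and \eqref{eq:touch}, $\rho(Z_\sigma)\le C\Lambda\sigma$ for $1\le\sigma\le d$. Put $u(x):=|x\cdot\theta-a|$. If $u\le d/2$, then $\rho(B_\sigma(x))\le C\Lambda(\sigma+u)$ for $1\le\sigma\le d/2$. Summing over dyadic $\sigma$ and using $k<0$, we get
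\[
\mm(x)\le C\Lambda(1+u)+Me^{-d/2}+C\chi Md^{k-1}\le C\Lambda(1+u).
\]
If $u>d/2$, we use $\mm\le1+2M$ and $e^{-u}\le e^{-d/2}$. It follows that $\int e^{-u}\rho\le C\Lambda$ and $\int e^{-u}\mm^\beta\rho\le C\Lambda^{1+\beta}$. Now apply \eqref{eq:Vprop}, \eqref{eq:weak} with $\xi=\nabla\psi_0$, and Lemma \ref{lem:ent} with $\omega=\Delta\psi_0$.
\end{proof}

\subsection{Tail Estimates}
We return to the setting of Theorem \ref{thm:main2}, with $N\ge1$, $\chi=1$ and unit mass.

\begin{proposition}\label{prop:tail}
There is $\eps_0=\eps_0(N,k,m)\in(0,1/2]$ with the following property. Let $K\ge1$ and $0<\eps\le1/2$, and if $k=-1$ assume $K^2\eps\le\eps_0$. Let $L$ be large enough, depending only on $N,k,m,K,\eps$ and $\int|x|^2\rho_0$. If $\Theta(t,L/4)\le K\eps L$ for all $t\in[0,T]$, then
\[
\Theta(t,a)\le\frac{\eps L^2}a\qquad\text{for all }a\ge L,\ t\in[0,T].
\]
\end{proposition}

\begin{proof}
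Put $b:=\eps L^2$, and let $\delta=\delta(N,k,m)\in(0,1)$ be fixed below. For $y\in\{L,2L,4L,\dots\}$ define $\lambda,h$ and, if $N\ge2$, $r$ by
\[
\lambda:=\frac{160Kb}{y^3},\qquad h^{m-1}:=\frac\delta Ky^k,\qquad hr^{N-1}:=\lambda .
\]
We first construct functions $V_y\ge U$ with two properties, valid for large $L$:
\begin{enumerate}[(a)]
\item $V_y(t,\theta,a)\le\Theta(t,y/4)+y^{-2}$ for $a\ge y/2$.
\item For a.e. $t$, if $a\ge y/2$ maximises $V_y(t,\theta,\cdot)-\frac\lambda2(\cdot-y)^2$ on $[a-y/4,a+y/4]$, then at that point $V_y-U\le b/(4y)$ and $\partial_tV_y\le C\lambda h^{m-1}-\frac14\mA$.
\end{enumerate}

\smallskip
\fbox{Case $N=1$} Take $V_y=U$, so that (a) is clear. At the maximum in (b) we have $\rho(\theta a)=U''(a)\le\lambda$, and \eqref{eq:1D} gives $\partial_tU\le\lambda^m-\mA$. Since $\lambda\le160K/y$ and $m-1>-k$, we have $\lambda\le h$ for large $L$.

\smallskip
\fbox{Case $N\ge2$} Rescale by \eqref{eq:scale} with these $h,r$. Let $\tilde V$ be the function \eqref{eq:V} of the rescaled solution, and set
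\[
V_y(t,\theta,a):=\lambda r^2\,\tilde V\big(r^{-2}h^{m-1}t,\theta,a/r\big).
\]
Then $0\le V_y-U\le2r\int e^{-|x\cdot\theta-a|/r}\rho$. Since $\kappa>0$,
\[
(r/y)^{N-1}=\frac{\lambda y}{hy^N}\le C_{K,\delta}\,y^{-\kappa/(m-1)} .
\]
So $d:=y/(8r)$ grows at least like a positive power of $y$. Splitting the integral at $x\cdot\theta=3y/8$ gives $V_y(a)\le U(y/4)+2re^{-d}$ for $a\ge y/2$, which proves (a).

The rescaled interaction strength is
\begin{equation}\label{eq:chi}
\tilde\chi=h^{1-m}\lambda r^{1+k}\le\frac{160K^2\eps}\delta\Big(\frac ry\Big)^{1+k}.
\end{equation}
This is at most $1$ for large $L$ if $k>-1$. It is also at most $1$ if $k=-1$, with $\eps_0:=\delta/160$. The rescaled mass $M=1/(\lambda r)$ is bounded by a power of $y$, and $\tilde\chi Md^{k-1}=8^{1-k}Kr/(\delta y)$ is small. Hence Lemma \ref{lem:one} applies with $\Lambda=1$. Scaling back and using \eqref{eq:AA}, we obtain the bound on $\partial_tV_y$ in (b), as well as $V_y-U\le C\lambda r^2\le b/(4y)$.

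\smallskip
Now define
\[
X(t):=\sup\Big\{y\Big[V_y(t,\theta,a)-\frac\lambda2(a-y)^2\Big]:\ y\in\{L,2L,4L,\dots\},\ \theta\in\Sp,\ |a-y|\le\frac y2\Big\}.
\]
By (a), $yV_y\le\int_{|x|>y/4}|x|^2\rho+1/y$. Thus $X(0)<b/2$ for large $L$, and only finitely many $y$ can give a value above $b/2$ on $[0,T]$. So $\max\{X,b/2\}$ is absolutely continuous there, and Remark \ref{rem:env} applies. Since $V_y\ge U$ and $\Theta$ is non-increasing in $a$,
\begin{equation}\label{eq:X}
\Theta(t,y)\le X(t)/y\ \text{ for }y=2^jL,\qquad\Theta(t,a)\le2X(t)/a\ \text{ for }a\ge L.
\end{equation}
It therefore suffices to show $X'\le0$ at almost every time at which $b/2<X<b$.

At such a time let $(y,\theta,a)$ attain the supremum. We have $\Theta(y/4)\le4Kb/y$, by \eqref{eq:X} if $y\ge4L$ and by hypothesis otherwise. So $\frac\lambda2(a-y)^2\le V_y\le5Kb/y$, that is, $|a-y|\le y/4$. Thus (b) applies, and $U(\theta,a)\ge b/(4y)$. For $R:=128N^2y$, \eqref{eq:tau} and \eqref{eq:X} give $\tau(R)\le b/(8y)\le a/8$. Lemma \ref{lem:attr} yields $\mA\ge c\,by^{k-3}$. Hence
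\[
X'\le y\big(C\lambda h^{m-1}-c\,by^{k-3}\big)=(160C\delta-c)\,by^{k-2},
\]
which is negative for a suitable $\delta=\delta(N,k,m)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:tight} for $k>-1$]
Take $\eps=1/2$, $K=4$ and $L$ large, so that also $\Theta(0,L/4)<2L$. As long as $\Theta(t,L/4)\le2L$, Proposition \ref{prop:tail} gives
\[
\Theta(t,L/4)\le\Theta(t,L)+3L/4\le5L/4 .
\]
By continuity, the hypothesis of the proposition holds for every $T$. Its conclusion and \eqref{eq:tau} give \eqref{eq:tight} for $R\ge2\sqrt NL$, and hence for all $R>0$.
\end{proof}

\subsection{The Endpoint $k=-1$}
Here $k=-1$, $N\ge2$ and $\chi=1$. Proposition \ref{prop:tail} now requires $\Theta(t,L/4)/L$ to be small, and we must show that this smallness persists. The pressure bound $C\Lambda^{1+\beta}$ of Lemma \ref{lem:one} has to compete with an attraction of order $\Lambda^2$. We shall improve it to $C\Lambda$ on average.

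Consider again a solution of arbitrary mass $M$. Let $\Lambda\ge1$, $R\ge\Lambda^2$, and let $B\ge3R$ be an integer. For each $\theta$ choose, in a Borel way, orthonormal coordinates $x=(x_1,x_\perp)$ with $x_1=x\cdot\theta$. For $z\in\mathbb Z^{N-1}$, let $\zeta_z(x_\perp)$ be the indicator function of the cube $z+[0,B]^{N-1}$, mollified at unit scale. Writing $\sum'_z:=B^{1-N}\sum_z$, we have
\begin{equation}\label{eq:zeta}
0\le\zeta_z\le1,\qquad\sz\zeta_z=1,\qquad\sz\big(|\nabla\zeta_z|+|D^2\zeta_z|\big)\le\frac CB .
\end{equation}
Let $V_z$ be defined by \eqref{eq:V} with the extra factor $\zeta_z$ in the integral. The bounds on $V''$ in \eqref{eq:Vprop} and \eqref{eq:slab} hold for $V_z''$ with $\zeta_z\rho$ in place of $\rho$. Also $\sum'_zV_z=V$, and $V_z''\le V''$ because $1-\zeta_z\ge0$.

Let $q$ be the even $C^1$ function with $q(0)=0$, $q''=1$ on $(-R,R)$ and $q''=16\Lambda$ elsewhere. Define
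\begin{equation}\label{eq:Gamma}
\begin{gathered}
\hat V(a):=\sz\max_\nu\int\big[V_z(a+s)-q(s)\big]d\nu(s),\\
\Gamma(t,\theta,y):=\max_{a\in\RR}\Big[\hat V(a)-\frac\Lambda2(a-y)^2\Big],
\end{gathered}
\end{equation}
where $\nu$ ranges over compactly supported probability measures with mean zero. The inner maximum is the concave envelope of $V_z(a+\cdot)-q$ at $0$. It is attained by a measure $\nu_z$ on two points $s_z^-\le0\le s_z^+$, possibly equal, at which this function touches one affine majorant. Hence
\begin{equation}\label{eq:slopes}
q'(s_z^+)-q'(s_z^-)=\int_{a+s_z^-}^{a+s_z^+}V_z''\le M ,
\end{equation}
so $|s_z^\pm|\le M$, and Remark \ref{rem:env} applies to $\Gamma$.

The function $\hat V$ is convex and $M$-Lipschitz. At a maximiser $a$ in \eqref{eq:Gamma} it is therefore differentiable, with $\hat V'(a)=\Lambda(a-y)$. Maximisers are non-decreasing in $y$, and so is $\hat V'(a)$. Consequently, if $a,\tilde a$ are maximisers for $y,\tilde y$,
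\begin{equation}\label{eq:expand}
|a-y|\le M/\Lambda,\qquad|a-\tilde a|\ge|y-\tilde y| .
\end{equation}

We call $(\theta,a)$ \emph{crowded} at time $t$ if the following two conditions hold, where $C_1$ is the absolute constant in \eqref{eq:morrey} below:
\begin{enumerate}[(C1)]
\item $\rho(Z_\sigma(\theta,a))\le C_1\Lambda\sigma$ for all $\sigma\ge R$;
\item some ball of radius $NB$ meets $Z_{3R}(\theta,a)$ in a set of mass at least $R/4$.
\end{enumerate}

\begin{lemma}\label{lem:two}
For every $\Lambda\ge1$ and all large $R$ there is $B$, depending on $\Lambda$ and $R$ but not on the solution or its mass, such that the following holds. For all $\theta$ and $y\ge2B+M/\Lambda$,
\[
0\le\Gamma(t,\theta,y)-U(t,\theta,y)\le M^2/\Lambda+3RM,
\]
and for a.e. $t$ and any maximiser $a$ in \eqref{eq:Gamma},
\[
\partial_t\Gamma(t,\theta,y)\le C\Lambda+C\Lambda^{1+\beta}\,\one_{\{(\theta,a)\text{ crowded}\}}-\tfrac14\mA(\theta,a).
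\]
\end{lemma}

\begin{proof}
\emph{Step 1: mass bounds.} Let $s^*:=\sup_z|s_z^\pm|$ and $f(a'):=\sum'_z\int V_z(a'+s)\,d\nu_z(s)$. The point $a$ maximises $f-\frac\Lambda2(\cdot-y)^2$ on $\RR$. By \eqref{eq:touch}, for all $\sigma>0$,
\begin{equation}\label{eq:f}
\int_{a-\sigma}^{a+\sigma}f''\le4\Lambda\sigma,\qquad\text{and hence}\qquad\int_{a-\sigma}^{a+\sigma}V''\le4\Lambda(\sigma+s^*).
\end{equation}
With \eqref{eq:slopes} and $V_z''\le V''$, this gives $16\Lambda(s^*-R)\le q'(s^*)\le8\Lambda s^*$. Therefore
\begin{equation}\label{eq:morrey}
s^*\le2R,\qquad\rho(Z_\sigma(\theta,a))\le C_1\Lambda\sigma\quad\text{for }\sigma\ge R.
\end{equation}
In particular $\hat V(a)\le V(a)+2RM$. Since $\hat V\ge V$, $|V'|\le M$ and $0\le V-U\le2M$, the bounds on $\Gamma-U$ follow.

Set $\Lambda_0:=1$ if $s^*\le R/2$, and $\Lambda_0:=\Lambda$ otherwise. In the second case $(\theta,a)$ is crowded. Indeed, \eqref{eq:slopes} gives $\int_{a-2R}^{a+2R}V_z''\ge R/2$ for some $z$, and so
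\[
\int\zeta_z\min\{1,e^{2R-|x_1-a|}\}\,\rho\,dx\ge R/3 .
\]
By \eqref{eq:morrey}, the complement of $Z_{3R}$ contributes at most $C\Lambda Re^{-R}\le R/12$. This proves (C2).

Next, let $s\in\{s_z^-,s_z^+\}$. We apply \eqref{eq:touch} to $V_z(a+\cdot)$ at $s$, with $g$ equal to $q$ plus an affine function. It shows that $\int_{|x_1-a-s|\le\sigma}\zeta_z\rho$ is at most $C\Lambda\sigma$ for all $\sigma\ge1$, and at most $C\sigma$ if in addition $s^*\le R/2$ and $\sigma\le R/4$. Since $R\ge\Lambda^2$, we get in all cases
\begin{equation}\label{eq:window}
\int_{|x_1-a-s|\le\sigma}\zeta_z\rho\,dx\le C\Lambda_0\,\sigma^{3/2}\qquad\text{for }\sigma\ge1.
\end{equation}

Put $\omega_0:=w(x_1-a)$, and let $D\ge R$ be chosen later. From \eqref{eq:morrey} we also obtain the cruder bounds
\begin{equation}\label{eq:crude}
\begin{gathered}
\mm(x)\le C_R(1+|x_1-a|),\qquad\int\omega_0\,(1+|x_1-a|)^\beta\rho\,dx\le C_R,\\
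\int_{|x-x'|>D}\frac{\rho(x')}{|x-x'|^2}\,dx'\le\frac{C_R}D(1+|x_1-a|).
\end{gathered}
\end{equation}

\emph{Step 2: the test function.} Let
\[
\psi(x):=\sz\zeta_z(x_\perp)\int\phi(x_1-a-s)\,d\nu_z(s),\qquad\omega:=\partial_1^2\psi .
\]
By Remark \ref{rem:env} and \eqref{eq:weak}, with $\psi$ frozen,
\begin{equation}\label{eq:dGamma}
\partial_t\Gamma=\int\rho^m\Delta\psi+\frac d{dt}\int\omega\,\Phi(\rho)-A[\nabla\psi].
\end{equation}
We have $e^{-2R}\omega_0\le\omega\le e^{2R}\omega_0$. Since $\nu_z$ has mean zero, Taylor's formula bounds $\int\phi(x_1-a-s)\,d\nu_z-\psi_0$ and its first two derivatives by $C_R\omega_0$. With \eqref{eq:zeta}, this gives
\begin{equation}\label{eq:hess}
|\nabla\psi-\nabla\psi_0|\le C_R\,\omega_0,\qquad|D^2\psi-\omega\,\theta\otimes\theta|+|\nabla_\perp\omega|\le\frac{C_R}B\,\omega_0 .
\end{equation}
So $\Delta\psi\le2\omega$ and $|\nabla\omega|\le2\omega$ for large $B$.

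\emph{Step 3: the attraction.} For pairs with $|x-x'|>D$ we replace $\psi$ by $\psi_0$. By \eqref{eq:crude} and \eqref{eq:hess}, the error is at most $C_R/D$. If $B>D$, then $a/2>D$, and these pairs include all those used in \eqref{eq:AA}. For the other pairs, \eqref{eq:hess} gives
\[
\big(\nabla\psi(x)-\nabla\psi(x')\big)\cdot(x-x')\ge-\frac{C_Re^D}B\,\omega_0(x)\,|x-x'|^2 .
\]
We estimate the pairs with $1<|x-x'|\le D$ by \eqref{eq:crude}, and obtain
\begin{equation}\label{eq:Apsi}
A[\nabla\psi]\ge\frac14\mA-\frac{C_R}D-\frac{C_{R,D}}B\Big(1+\iint_{|x-x'|\le1}\omega(x)\frac{\rho(x)\rho(x')}{|x-x'|}\Big).
\end{equation}

\emph{Step 4: the pressure.} Write
\[
\int\omega\,\mm^\beta\rho=\sz\iint\zeta_z(x_\perp)\,w(x_1-a-s)\,\mm(x)^\beta\rho(x)\,dx\,d\nu_z(s).
\]
For a given $x$, at most $CDB^{N-2}$ indices $z$ have $\zeta_z(x_\perp)>0$ and $\zeta_z\not\equiv1$ on $B_D(x)$. By \eqref{eq:crude}, these terms contribute at most $C_RD/B$ in total. If instead $\zeta_z\equiv1$ on $B_D(x)$, we estimate $\mm(x)$ by \eqref{eq:window} inside $B_D(x)$ and by \eqref{eq:crude} outside. The kernel in $\mm$ decays with exponent $2>3/2$, so for $D$ large depending on $R$,
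\[
\mm(x)\le C\Lambda_0\,(1+|x_1-a-s|)^{3/2}.
\]
The first inequality in \eqref{eq:f} gives $\sum'_z\int\!\int_{|x_1-a-s|\le\sigma}\zeta_z\rho\,dx\,d\nu_z\le C\Lambda\sigma$ for $\sigma\ge1$. As $w$ decays exponentially,
\begin{equation}\label{eq:press}
\int\omega\,\mm^\beta\rho\le C\Lambda_0^\beta\Lambda+C_RD/B .
\end{equation}
We conclude by inserting Lemma \ref{lem:ent}, \eqref{eq:Apsi} and \eqref{eq:press} into \eqref{eq:dGamma}, choosing first $D$ and then $B$ large.
\end{proof}

We next show that few hyperplanes are crowded, after averaging over directions and over many scales $R$. For $\ell>0$ write
\[
\langle g\rangle:=\frac1\ell\int_{\Sp}\int_\ell^{2\ell}g(\theta,y)\,dy\,d\theta .
\]

\begin{proposition}\label{prop:core}
Let $0<\gamma<1/4$, and let $\ell$ be large enough, depending only on $N,m,\gamma$. For every solution as in Theorem \ref{thm:main2} there is a locally absolutely continuous function $\mG(t)$ such that, with $M=1$ the mass,
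\begin{equation}\label{eq:core}
|\mG-\langle U\rangle|\le C\gamma\Big(M\ell+\int|x|\rho\Big),\qquad
\mG'\le\gamma\frac{M^2}{\ell^2}-\frac14\Big\langle\min_{|a-y|\le\gamma\ell}\mA(\theta,a)\Big\rangle .
\end{equation}
\end{proposition}

\begin{proof}
We shall choose, in this order, $\Lambda$ large, $\delta$ small, an integer $J$, scales $R_1<\dots<R_J$, and finally $\ell$. Let $B_j$ and $\Gamma_j$ correspond to $R_j$ in Lemma \ref{lem:two}. We take $R_1$ large and $\delta R_{j+1}>2NB_j$.

The rescaling \eqref{eq:scale} with $h=\mu^{N-1}$, $r=\mu^{m-2}$ preserves $\chi=1$ and the form of \eqref{eq:core}. It changes the mass to $\mu^{-\kappa}$ and the ratio $M/\ell$ to $\mu^{-(N-1)(m-1)}/\ell$. Choose $\mu$ so that this ratio is $\gamma\Lambda$. Then $\mu\to0$ as the original $\ell$ tends to infinity. So it suffices to prove \eqref{eq:core} when
\[
M=\gamma\Lambda\ell\quad\text{and $\ell$ is large.}
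\]
Let $\mC_j(t)\subset\Sp\times[\ell/2,5\ell/2]$ be the set of pairs which are crowded at scale $R_j$, and let $|\mC_j|$ be its $d\theta\,da$ measure. By Lemma \ref{lem:two} and \eqref{eq:expand},
\begin{equation}\label{eq:Gj}
\frac d{dt}\langle\Gamma_j\rangle\le C\Lambda+C\Lambda^{1+\beta}\frac{|\mC_j|}\ell-\frac14\Big\langle\min_{|a-y|\le\gamma\ell}\mA\Big\rangle .
\end{equation}

\emph{Step 1: counting crowded hyperplanes.} For $x\in\RR^N$ let
\[
E_j(x):=\big\{\theta:\ |x\cdot\theta|\le3\ell,\ \ \rho(Z_\sigma(\theta,x\cdot\theta))\le4C_1\Lambda\sigma\text{ for all }\sigma\ge R_j\big\}.
\]
Split $\RR^N$ into
\[
X_j^1:=\{|E_j(x)|\le\delta\},\qquad X_j^2:=\{|E_j(x)|>\delta,\ \rho(B_{\delta R_j}(x))\ge R_j/8\},
\]
and the remainder $X_j^3$. The sets $X_j^2$ are pairwise disjoint if $32C_1\Lambda\delta<1$. Indeed, if $E_i(x)\ne\emptyset$ and $i<j$, then $\rho(B_{\delta R_j}(x))\le4C_1\Lambda\delta R_j<R_j/8$. The sets
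\[
\Pi_j:=\{(x,x'):\ x\in X_j^3,\ \delta R_j\le|x-x'|\le2NB_j\}
\]
are pairwise disjoint as well.

Let $(\theta,a)\in\mC_j$, let $Z:=Z_{3R_j}(\theta,a)$, and let $Q\subset Z$ be the set in (C2). By (C1), $\theta\in E_j(x)$ for all $x\in Q$. One of the three sets $Q\cap X_j^i$ has mass at least $R_j/12$. For $x\in X_j^3$ we also have $\rho(Q\setminus B_{\delta R_j}(x))\ge R_j/8$. Hence
\[
1\le\frac C{R_j}\int_Z\Big(\one_{X_j^1}(x)\one_{E_j(x)}(\theta)+\one_{X_j^2}(x)\Big)\rho\,dx+\frac C{R_j^2}\iint_{\Pi_j\cap(Z\times Z)}\rho(x)\rho(x') .
\]
We integrate this over $\mC_j$, using
\begin{equation}\label{eq:band}
\big|\{\theta:|\theta\cdot(x-x')|\le s\}\big|\le Cs/|x-x'|
\end{equation}
with $s=6R_j$. Summing in $j$, we find
\begin{equation}\label{eq:count}
\sum_j|\mC_j|\le C\delta JM+CM+CI,\qquad I:=\sum_j\iint_{\Pi_j}\frac{\rho(x)\rho(x')}{|x-x'|} .
\end{equation}

\emph{Step 2: a bound for $I$.} Let $\Lambda_*:=C_2\Lambda\delta^{-2}$ with $C_2$ a large constant, and
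\[
\Gamma_*(t,\theta,y):=\max_a\Big[V(a)-\frac{\Lambda_*}2(a-y)^2\Big],\qquad G_*(t):=\int_{\Sp}\int_{-4\ell}^{4\ell}\Gamma_*\,dy\,d\theta .
\]
By Lemma \ref{lem:one} with $d=\infty$, we have $\partial_t\Gamma_*\le C\Lambda_*^{1+\beta}-A[\nabla\psi_0]$, where $\psi_0$ is centred at the smallest maximiser $a$. The integrand of $A[\nabla\psi_0]$ is non-negative, and we bound from below the contribution of a pair $(x,x')\in\Pi_j$.

By \eqref{eq:band}, the directions $\theta\in E_j(x)$ with $u:=|\theta\cdot(x-x')|\ge c\delta|x-x'|$ have measure at least $\delta/2$. Fix one of them, and note that $u\ge c\delta^2R_j\ge2$. Let $a_0$ be the midpoint of $x\cdot\theta$ and $x'\cdot\theta$. The definition of $E_j(x)$ and \eqref{eq:Vprop} give, for all $a$,
\[
|V'(a)-V'(a_0)|\le C\Lambda\big(|a-a_0|+u+R_j\big).
\]
Let $y$ be within distance $u/8$ of $a_0-V'(a_0)/\Lambda_*$. Then $|y|\le4\ell$ for large $\ell$. The maximiser satisfies $a=y+V'(a)/\Lambda_*$, so
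\[
|a-a_0|\le\frac u8+\frac{C\Lambda}{\Lambda_*}\big(|a-a_0|+\delta^{-2}u\big).
\]
For $C_2$ large this forces $|a-a_0|\le u/2$. Thus $a$ lies between $x\cdot\theta$ and $x'\cdot\theta$, and $|\phi'(x\cdot\theta-a)-\phi'(x'\cdot\theta-a)|\ge1/5$. After integration in $y$ and $\theta$, the pair contributes at least $c\delta^3|x-x'|^{-1}$. We have shown
\begin{equation}\label{eq:Gstar}
G_*'\le C\Lambda_*^{1+\beta}\ell-c\delta^3I .
\end{equation}

\emph{Step 3: conclusion.} Set
\[
\mG:=\frac1J\sum_{j=1}^J\langle\Gamma_j\rangle+\frac{C_3\Lambda^{1+\beta}}{\delta^3J\ell}\,G_* .
\]
For a large constant $C_3$, the term $I$ in \eqref{eq:count} is absorbed by \eqref{eq:Gstar}. Since $M\le\Lambda\ell$, \eqref{eq:Gj} gives
\[
\mG'\le C\Lambda+C\Lambda^{2+\beta}\delta+\frac{C_{\Lambda,\delta}}J-\frac14\Big\langle\min_{|a-y|\le\gamma\ell}\mA\Big\rangle .
\]
Choose $\Lambda$ with $C\Lambda+2\le\gamma^3\Lambda^2=\gamma M^2/\ell^2$. Then choose $\delta$ and $J$ so that the second and third terms are each at most $1$. This proves the second inequality in \eqref{eq:core}.

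For the first, Lemma \ref{lem:two} gives $0\le\Gamma_j-U\le2\gamma M\ell$ for large $\ell$. Moreover $0\le G_*\le C\ell(M\ell+\int|x|\rho)$. So it is enough to require also $J\ge C_3\Lambda^{1+\beta}/(\gamma\delta^3)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:tight} for $k=-1$]
If $|x|>4\ell$, then $x\cdot\theta-2\ell\ge|x|/4$ for a fixed proportion of the directions $\theta$. Hence
\[
\Theta(t,4\ell)\le\int(|x|-4\ell)_+\,\rho\le C_4\langle U\rangle(t).
\]
Let $\eta>0$ be small, depending only on $N,m$, and put
\[
\gamma:=\eta^2,\qquad K:=\frac{\eps_0}{C_4\eta},\qquad\eps:=\frac{(C_4\eta)^2}{\eps_0},\qquad L:=16\ell .
\]
Then $K^2\eps=\eps_0$ and $K\eps=C_4\eta$. Take $\ell$ so large that Propositions \ref{prop:tail} and \ref{prop:core} apply and $\langle U\rangle(0)\le\eta^2\ell$.

Suppose that $\langle U\rangle\le\eta\ell$ on $[0,T]$. Then the hypothesis of Proposition \ref{prop:tail} holds. By \eqref{eq:tau}, we get $\tau(2\sqrt NL)\le C\eta^2\ell$ and $\int|x|\rho\le C\ell$ on $[0,T]$. For $y\in[\ell,2\ell]$ and $|a-y|\le\gamma\ell$, Lemma \ref{lem:attr} gives $\mA(\theta,a)\ge c\ell^{-3}(U(\theta,y)-C\eta^2\ell)$. So \eqref{eq:core} becomes
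\[
|\mG-\langle U\rangle|\le C\eta^2\ell,\qquad\mG'\le-c\ell^{-3}\big(\mG-C\eta^2\ell\big).
\]
It follows that $\langle U\rangle\le C\eta^2\ell\le\eta\ell/2$ on $[0,T]$, provided $\eta$ is small. By continuity, $\langle U\rangle\le\eta\ell$ for all times. Proposition \ref{prop:tail} and \eqref{eq:tau} now give \eqref{eq:tight}.
\end{proof}

\begin{remark}\rm
For $k<-1$ the factor $(r/y)^{1+k}$ in \eqref{eq:chi} is large, and the argument breaks down. Heuristically, a long self-bound filament, which no transversal hyperplane can avoid, then carries more pressure than the long-range attraction can balance.
\end{remark}

\section{Long-Time Asymptotics}\label{sec:conv}

Once mass is confined, convergence follows by the compactness argument of \cite{CHVY}. In one dimension we allow $m\ge m^*$, so we first record that the transport proof of \cite[Section 4]{CHMV} needs no H\"older regularity.

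\begin{lemma}\label{lem:1D}
Let $N=1$, and let $\rho\in\mY\cap L^\infty$ satisfy $\rho^m=P$, with $P$ as in \eqref{eq:1D}. Then $\rho$ is the only global minimiser of $\mF$ in $\mY$.
\end{lemma}

\begin{proof}
Let $T$ be the monotone map pushing $\rho$ onto a minimiser $\bar\rho$, and let $T'$ be its a.e. derivative. By \cite{McCann},
\[
\int\bar\rho^m=\int(T')^{1-m}\rho^m=\int(T')^{1-m}P .
\]
The quotient $z:=(T(x)-T(x'))/(x-x')$ is at least the mean of $T'$ on $[x',x]$. So Fubini's theorem and Jensen's inequality give
\[
\mF[\bar\rho]\ge\iint_{x'<x}\Big(\frac{z^{1-m}}{m-1}+\frac{z^k}k\Big)(x-x')^k\rho(x)\rho(x')\,dxdx' .
\]
Since $m>1-k$, the bracket has its only minimum at $z=1$. For $z\equiv1$ the integral equals $\mF[\rho]$. Hence $T$ is a translation, and $\rho=\bar\rho$ because both are centred.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Estimate \eqref{eq:tight} was proved in Section \ref{sec:conf}. Let $t_n\to\infty$. As $\mF$ is bounded below, \eqref{eq:EI} provides $s_n\in[t_n,t_n+1]$ at which \eqref{eq:weak} holds and $\int\rho|v|^2(s_n)\to0$. It also shows that the Wasserstein distance between $\rho(t_n)$ and $\rho(s_n)$ tends to $0$.

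By \eqref{eq:tight} and the $L^\infty$ bound, along a subsequence both sequences converge to the same $\rho_\infty\in\mY\cap L^\infty$, weakly in every $L^p$, $1\le p<\infty$. The interaction energy, $A[\xi]$ and $P(a)$ are continuous along such sequences, because the region $|x-x'|\le\eps$ contributes uniformly little.

If $N\ge2$, \eqref{eq:flux} bounds $\rho(s_n)^m$ in $H^1$. With \eqref{eq:tight}, this gives $\rho(s_n)\to\rho_\infty$ strongly in $L^m$. In the limit, $\nabla\rho_\infty^m=-\rho_\infty\nabla(W_k\ast\rho_\infty)$. The right hand side lies in $L^p$ for all large $p$, so $\rho_\infty$ is H\"older continuous, as Definition \ref{def:ss} requires when $k=1-N$. Thus $\rho_\infty$ is a stationary state, and by Theorem \ref{thm:main1} it is the unique minimiser $\bar\rho$.

If $N=1$, \eqref{eq:1D} shows that $\rho(s_n)^m$ converges pointwise to the function $P$ associated with $\rho_\infty$. The convergence is again strong in $L^m$, and Lemma \ref{lem:1D} identifies $\rho_\infty$ as the unique minimiser $\bar\rho$.

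In both cases $\mF[\rho(s_n)]\to\mF[\bar\rho]$, and so $\mF[\rho(t)]\to\mF[\bar\rho]$ by monotonicity. Since the interaction energy converges along $t_n$, we get $\|\rho(t_n)\|_m\to\|\bar\rho\|_m$. Hence $\rho(t_n)\to\bar\rho$ strongly in $L^m$. Tightness and the $L^\infty$ bound extend this to all $1\le p<\infty$. The sequence $t_n$ was arbitrary, which completes the proof.
\end{proof}

\appendix
\section{The Local Entropy Estimate}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:ent}]
Let $g:=(\rho^{(m-\alpha)/2}-1)_+$. On $\{\rho>1\}$ we have, with positive constants,
\[
\nabla\Phi'(\rho)\cdot\nabla\rho^m=c|\nabla g|^2,\quad|\nabla\rho^m|=C\rho^{\frac{m+\alpha}2}|\nabla g|,\quad\rho|\nabla\Phi'(\rho)|=C\rho^{\frac{2-m-\alpha}2}|\nabla g| .
\]
On this set also $\rho^{2-m-\alpha}\le\rho^{2-m_c}\le\rho$. So \eqref{eq:flux}, \eqref{eq:chain} and Young's inequality give
\begin{equation}\label{eq:A1}
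\frac d{dt}\int\omega\,\Phi(\rho)\le-c\int\omega|\nabla g|^2+C\int_{\rho>1}\omega\Big(\rho^{m+\alpha}+\rho^{2-m_c}|\chi\nabla S_k|^2\Big).
\end{equation}
Tile $\RR^N$ by unit cubes $Q$, and let $Q^*$ be the concentric cube of side $3$. On $Q^*$, each of $\omega$ and $\mm$ varies by a bounded factor, and $\rho(Q^*)\le C\mm$.

\emph{The dissipation.} Put $q:=m-\alpha+2/N$ and $p_0:=2/(m-\alpha)<2$, so that $p_0q=2+2p_0/N$. The Gagliardo--Nirenberg inequality on $Q$ reads
\[
\int_Qg^{p_0q}\le C\Big(\int_Qg^{p_0}\Big)^{2/N}\int_Q|\nabla g|^2+C\Big(\int_Qg^{p_0}\Big)^q .
\]
For $p_0<1$ it follows from the version with the $L^1$ norm by H\"older's inequality. We have $g^{p_0}\le\rho$ and $\rho^q\le C(g^{p_0q}+\rho)$. Summing over $Q$ gives
\begin{equation}\label{eq:A2}
\int\omega\,\mm^{-2/N}\rho^q\le C\int\omega|\nabla g|^2+C\int\omega\,\mm^q\rho .
\end{equation}

\emph{The drift.} On $Q$ we have $|\chi\nabla S_k|\le C\mm+|H|$, where $H:=\nabla W_k\ast(\rho\one_{Q^*})$. Let
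\[
b:=\frac{2(N+k-1)}N\ge0,\qquad p:=\frac{4-m_c}{1+b}=\frac{3N+k}{3N+2k-2}>1,\qquad\frac1{p_1}:=\frac1p-\frac b2 .
\]
Then $(2-m_c)/p+2/p_1=1$, and in particular $p\le p_1<\infty$. The HLS inequality, or the Calder\'on--Zygmund inequality if $b=0$, gives $\|H\|_{p_1}\le C\|\rho\|_{L^p(Q^*)}$. Using H\"older's inequality twice,
\begin{equation}\label{eq:A3}
\int_Q\rho^{2-m_c}|H|^2\le C\Big(\int_{Q^*}\rho^p\Big)^{1+b}\le C\rho(Q^*)^b\int_{Q^*}\rho^{m_c+2/N}.
\end{equation}
In the same way, the HLS and H\"older inequalities give
\begin{equation}\label{eq:A4}
\iint_{Q^*\times Q^*}|x-x'|^k\rho(x)\rho(x')\le C\rho(Q^*)^{2-m_c}\int_{Q^*}\rho^{m_c}.
\end{equation}

\emph{Absorption.} Let $q_0:=\max\{m+\alpha,\,m_c+2/N\}$. By \eqref{eq:A1}--\eqref{eq:A4} and $b<2$, the left hand side in Lemma \ref{lem:ent} is at most
\[
\int\omega\Big(-c\,\mm^{-2/N}\rho^q+C\mm^2\rho^{q_0}+C\mm^{q+2}\rho\Big)dx .
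\]
The choice of $\alpha$ ensures $1<q_0<q$; this is where $m>m_c$ is used. Young's inequality then gives $C\mm^2\rho^{q_0}\le c\,\mm^{-2/N}\rho^q+C'\mm^\beta\rho$ for some $\beta\ge q+2$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} H.~W. Alt and S.~Luckhaus. Quasilinear elliptic-parabolic differential equations. \emph{Math. Z.}, 183:311--341, 1983.

\bibitem{AGS} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, second edition, 2008.

\bibitem{BRB} J.~Bedrossian, N.~Rodr\'iguez, and A.~L. Bertozzi. Local and global well-posedness for aggregation equations and Patlak--Keller--Segel models with degenerate diffusion. \emph{Nonlinearity}, 24:1683--1714, 2011.

\bibitem{CC} L.~A. Caffarelli and X.~Cabr\'e. \emph{Fully nonlinear elliptic equations}. American Mathematical Society, 1995.

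\bibitem{CCH} V.~Calvez, J.~A. Carrillo, and F.~Hoffmann. Uniqueness of stationary states for singular Keller--Segel type models. \emph{Nonlinear Anal.}, 205:112222, 2021.

\bibitem{CCY} J.~A. Carrillo, K.~Craig, and Y.~Yao. Aggregation-diffusion equations: dynamics, asymptotics, and singular limits. In \emph{Active Particles, Volume 2}. Birkh\"auser, 2019.

\bibitem{CHVY} J.~A. Carrillo, S.~Hittmeir, B.~Volzone, and Y.~Yao. Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics. \emph{Invent. Math.}, 218:889--977, 2019.

\bibitem{CHMV} J.~A. Carrillo, F.~Hoffmann, E.~Mainini, and B.~Volzone. Ground states in the diffusion-dominated regime. \emph{Calc. Var. Partial Differential Equations}, 57:127, 2018. arXiv:1705.03519.

\bibitem{CGHMV} H.~Chan, M.~d.~M. Gonz\'alez, Y.~Huang, E.~Mainini, and B.~Volzone. Uniqueness of entire ground states for the fractional plasma problem. \emph{Calc. Var. Partial Differential Equations}, 59:195, 2020.

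\bibitem{DYY} M.~G. Delgadino, X.~Yan, and Y.~Yao. Uniqueness and nonuniqueness of steady states of aggregation-diffusion equations. \emph{Comm. Pure Appl. Math.}, 75:3--59, 2022.

\bibitem{Deng1} Y.~Deng. Quantitative stability of aggregation-diffusion under local attraction. arXiv:2610.07264, 2026.

\bibitem{Deng2} Y.~Deng. Sharp quantitative convergence of compactly supported aggregation-diffusion. arXiv:2610.29000, 2026.

\bibitem{KY} I.~Kim and Y.~Yao. The Patlak--Keller--Segel model and its variations: properties of solutions via maximum principle. \emph{SIAM J. Math. Anal.}, 44:568--602, 2012.

\bibitem{LY} E.~H. Lieb and H.-T. Yau. The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics. \emph{Comm. Math. Phys.}, 112:147--174, 1987.

\bibitem{McCann} R.~J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.}, 128:153--179, 1997.

\bibitem{Shu1} R.~Shu. Equilibration of aggregation-diffusion equations with weak interaction forces. arXiv:2003.04230, 2020.

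\bibitem{Shu2} R.~Shu. Tightness of radially-symmetric solutions to 2D aggregation-diffusion equations with weak interaction forces. arXiv:2006.01955, 2020.

\bibitem{Vaz} J.~L. V\'azquez. \emph{The porous medium equation: mathematical theory}. Oxford University Press, 2007.

\bibitem{Zhang} Y.~P. Zhang. On a class of diffusion-aggregation equations. \emph{Discrete Contin. Dyn. Syst.}, 40:907--932, 2020. arXiv:1801.05543.

\bibitem{NL} \emph{Global existence for aggregation diffusion models with nonlinear field interactions}. Preprint arXiv:2612.07451, 2026.

\end{thebibliography}

\end{document}
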